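\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\Fix}{\operatorname{Fix}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newenvironment{remarks}{\vskip 8pt\noindent{\bf Remarks.}\begin{itemize}}{\end{itemize}}

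\title{Persistence of lower dimensional tori\\ without Mel'nikov conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Elliptic lower dimensional tori of Hamiltonian systems are known to persist
outside a dense set of gaps, caused by normal-internal resonances.
We show that, under a twist condition and for almost every analytic
perturbation, they persist inside all these gaps as well.
The result holds in any codimension, simultaneously for all internal
frequencies in a Diophantine class, all values of the normal frequencies and
all small values of the perturbation parameter.
In the same sense a maximal torus with $p$ resonances leaves at least $2^p$
lower dimensional tori for every small value of the perturbation parameter.
\end{abstract}

\bigskip
\textbf{MSC-class:} 37J40

\section{Introduction}

The perturbation theory of elliptic lower dimensional tori goes back to
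Mel'nikov~\cite{Mel} and Moser~\cite{Mos65,Mos67}, with general proofs by
Eliasson~\cite{El88} and P\"oschel~\cite{Po}; see~\cite{BHS} for a survey.
Next to a Diophantine condition on the internal frequencies, these theorems
impose two Mel'nikov conditions on the normal frequencies.
Bourgain~\cite{Bou} and Xu and You~\cite{XY} removed the second one.
The first one has remained, and it cuts a dense set of gaps into a typical
family of tori.

\medskip\noindent
What happens at one fixed resonance is studied by Broer, Ciocci, Han{\ss}mann
and Vanderbauwhede~\cite{BCHV} and in~\cite{BHJVW}.
There the remaining resonances are still excluded, so each gap contains new gaps.
In this paper we pass through all resonances.
For almost every perturbation of a Hamiltonian system with twist, no
arithmetic condition on the normal frequencies is needed.

\subsection{Setting and results}

Let $0\le m\le n$. On $\T^n\times\R^m\times\R^{2p}$, where $\T=\R/2\pi\Z$, we
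use co-ordinates $(x,y,z)$ and abbreviate $w=(y,z)$. We regard $\R^m$ as the
subspace $\R^m\times\{0\}$ of~$\R^n$. A function $H$ and a vector
$\omega\in\R^n$ define the system
\begin{equation}\label{system}
 \dot x_j=\partial_{y_j}H,\quad \dot y_j=-\partial_{x_j}H\quad(j\le m),\qquad
 \dot x_j=\omega_j\quad(j>m),\qquad \dot z=J\partial_zH,
\end{equation}
with $J$ the standard symplectic matrix. For $m=n$ this is an autonomous
Hamiltonian system and for $m=0$ it is a quasi-periodically forced one.
The unperturbed Hamiltonian $H_0(w,\nu)$ is real analytic and may depend on
finitely many external parameters~$\nu$.

Fix $\gamma,\tau>0$. Throughout, $P$ is a compact set of triples
$(\omega,w_0,\nu)$ such that
\begin{equation}\label{dioph}
 |\langle k,\omega\rangle|\ge\gamma|k|^{-\tau}\quad\text{for all }k\in\Z^n\setminus\{0\},
\end{equation}
$\partial_yH_0(w_0,\nu)=(\omega_1,\dots,\omega_m)$ and
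$\partial_zH_0(w_0,\nu)=0$. Thus $\T^n\times\{w_0\}$ is an unperturbed
invariant torus with frequency vector~$\omega$. A \emph{continuation} of this
torus is a mapping $u=(u_x,u_y,u_z):\T^n\to\R^m\times\R^m\times\R^{2p}$ for which
\begin{equation}\label{embedding}
 U(\theta)=\bigl(\theta+u_x(\theta),\,y_0+u_y(\theta),\,z_0+u_z(\theta)\bigr)
\end{equation}
takes the solutions of $\dot\theta=\omega$ to solutions of~\eqref{system}.
Together with the size $\eps$ of the perturbation, we collect all parameters
in $\lambda=(\omega,w_0,\nu,\eps)\in\R^s$.

To give a meaning to `almost every perturbation', take any real analytic
$f(x,w,\nu)$ and any $\sigma>0$, and put
\begin{equation}\label{brick}
 H=H_0+\eps f_t,\qquad
 f_t=f+\sum_{k\in\Z^n}\ \sum_{|\ell|\le 2s+2}t_{k\ell}\,\e^{-\sigma|k|}
 \bigl(\cos\langle k,x\rangle+\sin\langle k,x\rangle\bigr)\,w^\ell .
\end{equation}
The coefficients $t_{k\ell}$ are independent and uniformly distributed in
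$[-1,1]$, with joint distribution~$\PP$. Since $f$ is arbitrary, a property that
holds for $\PP$-almost every $t$ is prevalent in the sense of~\cite{HSY}.

\medskip\noindent
Our first result concerns elliptic tori. Write $I_j=\frac12(z_j^2+z_{p+j}^2)$
and let
\begin{equation}\label{birkhoff}
 H_0=N(y,I,\nu)+O(|z|^5),\qquad w_0=(y_0,0).
\end{equation}
The normal frequencies are $\Omega=\partial_IN(y_0,0,\nu)$. They may vanish,
coincide, or satisfy any number of resonances with~$\omega$.

\begin{definition}\label{twist}
The Hamiltonian~\eqref{birkhoff} has \emph{twist} at $(y_0,\nu)$ if, at
$(y_0,0,\nu)$, the matrix $N_{yy}$ is invertible and all principal minors of
\[
 T=N_{II}-N_{Iy}N_{yy}^{-1}N_{yI}
\]
are non-zero. (For $m=0$ read $T=N_{II}$.)
\end{definition}

\noindent
This is an open and dense condition on the Hessian of $N$. It holds whenever
that Hessian is definite.

\begin{theorem}\label{elliptic}
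Let $H_0$ be of the form~\eqref{birkhoff}, with twist at all points of~$P$, and
let $0<\vartheta<\frac13$. There are constants $C_j$ such that for every
sufficiently small $\eps_0>0$ the following holds outside a set $\cN$ of
sequences $t$ with
\begin{equation}\label{measure}
 \PP(\cN)\le\exp(-|\log\eps_0|^3).
\end{equation}
For \emph{every} $(\omega,w_0,\nu)\in P$ and \emph{every} $|\eps|\le\eps_0$ the
torus $\T^n\times\{w_0\}$ has a Gevrey smooth continuation $u$ for
$H_0+\eps f_t$, and
\begin{equation}\label{close}
 \|u\|_{C^j}\le C_j|\eps|^\vartheta\qquad\text{for all }j\ge0.
\end{equation}
In particular, for almost every $t$ this is true with some $\eps_0=\eps_0(t)>0$.
\end{theorem}

\noindent
The order of the quantifiers is the point of the theorem. The perturbation is
chosen first, and then no parameter value is excluded. Without twist the
conclusion is false, and the bound $\frac13$ cannot be raised, see
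Example~\ref{exone}.

\medskip\noindent
Our second result concerns the break-up of resonant tori. Now
$z=(\varphi,I)\in\T^p\times\R^p$ and $H_0=H_0(y,I,\nu)$. In~\eqref{brick} we
accordingly let $k$ run through $\Z^{n+p}$, replace $x$ by $(x,\varphi)$, and
take monomials in $(y,I)$. Let $V_t(w,\nu)$ be the average of $f_t$ over
$x\in\T^n$.

\begin{theorem}\label{resonant}
Let the Hessian of $H_0$ with respect to $(y,I)$ be invertible at all points
of~$P$, and let $0<\vartheta<1$. Then the conclusion of Theorem~\ref{elliptic}
holds for all $(\omega,w_0,\nu)\in P$ that satisfy
\begin{equation}\label{critical}
 \partial_\varphi V_t(w_0,\nu)=0,\qquad
 \bigl\|\bigl(\partial_\varphi^2V_t(w_0,\nu)\bigr)^{-1}\bigr\|\le1/\gamma .
\end{equation}
\end{theorem}

\noindent
The index of the critical point and the sign of $\eps$ are arbitrary.

\subsection{Normal-internal resonances}

The Mel'nikov conditions bound
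$\langle k,\omega\rangle+\langle j,\Omega\rangle$ from below for $|j|=1$ and
$|j|=2$. At a resonance with $|j|=1$ the linearized equation for the torus has
in general no solution, so the non-linear terms must take over.
In co-rotating co-ordinates, possibly on a covering space, the resonant normal
frequencies become zero. After averaging, the tori appear as equilibria of a
degenerate autonomous system, cf.~\cite{BCHV,BHJVW}. These equilibria have new
normal frequencies, which meet new resonances, and the twist that was assumed
at the start need not be present at them. A result for all parameter values has
to deal with an infinite sequence of such events.

\medskip\noindent
The same gaps appear in the setting of Theorem~\ref{resonant}.
Treshch\"ev~\cite{Tre} obtained the hyperbolic tori for all small~$\eps$.
Tori with elliptic directions have been obtained for most
frequencies~\cite{CKLY,LY} or, at a fixed frequency, for a Cantor set of values
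of~$\eps$, see~\cite{GG}. A different line of work asks for the survival of one
torus, or of $p+1$ tori, under \emph{every} perturbation. Results of that kind
in~\cite{BK,Ch96,Ch99,CG,Tru} require $n=1$, $p=1$, a reversing symmetry or a
special signature of the Hessian. Theorem~\ref{resonant} makes no claim for
every perturbation. For almost every one it gives a torus for each
non-degenerate critical point and each small~$\eps$.

\medskip\noindent
The proof has three ingredients. First, resonances are removed by rotations
instead of being avoided, as in Eliasson's work~\cite{El92} on linear systems.
Secondly, we follow a small cluster of equilibria with non-zero Brouwer degree
instead of a single equilibrium. The degree is a familiar tool for degenerate
tori, see e.g.~\cite{DJL}. Here it also survives each change of rotating frame,
because the normal form has a torus symmetry.

Thirdly, the clusters have to shrink. The action is almost constant on a
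connected set of approximate tori. A large cluster therefore contains $s+2$
well separated approximate tori with almost equal actions. These are $s+1$
conditions on $s$ parameters, so for most perturbations this does not happen
at any parameter value. Separating actions by generic perturbations is an idea
of Ma\~n\'e~\cite{Man} and of Bernard and Contreras~\cite{BC}, who use it for
minimizing measures. We make it quantitative by means of Yomdin's version of
Sard's theorem~\cite{Yom}. The scale by scale estimate on a product measure
such as~$\PP$ is in the spirit of~\cite{KH}.

\subsection{Contents and conclusions}

Section~\ref{applications} contains two examples. In Section~\ref{main} we
formulate the induction as two propositions and derive both theorems from them.
The propositions are proved in Section~\ref{proofs}. Three auxiliary lemmas of
a general nature are in the Appendix.

\medskip\noindent
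Our conclusion is that in typical systems with twist the Mel'nikov gaps do not
obstruct the existence of the tori. We do not show that the exceptional set of
perturbations is empty. Neither do we claim that the tori in the gaps are unique,
analytic or reducible to Floquet form. The third ingredient above uses the
action, so the reversible setting of~\cite{BCHV} is not covered.

\section{Applications}\label{applications}

In Theorem~\ref{elliptic} the monomials $w^\ell$ may be formed with any other
analytic co-ordinates $\iota(w,\nu)$ instead of~$w$. The proof is written so as
to include this, and we use it in the first example.

\begin{ex}\label{exone}\textbf{(Response solutions for all normal frequencies)}
Take $m=0$ and $p$ Duffing oscillators
\[
 H_0=\sum_{j=1}^p\bigl(\tfrac12v_j^2+\tfrac12\Omega_j^2q_j^2+\tfrac14q_j^4\bigr),
\]
coupled and forced by $\eps f_t(x,q,v)$ with $\dot x=\omega$. The external
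parameter $\nu=\Omega$ runs through a cube $[\Omega_-,\Omega_+]^p$ with
$\Omega_->0$. Normalizing each oscillator separately gives~\eqref{birkhoff} with
a positive diagonal matrix~$T$. Hence for almost every $t$ there is
$\eps_0>0$ such that a response solution satisfying~\eqref{close} exists for
all $|\eps|\le\eps_0$ and all $\Omega$ in the cube. The problem goes back
to~\cite{Mos65}, where resonant values of $\Omega$ are excluded.

\medskip\noindent
To see the r\^ole of the twist let $p=1$ and $H_0=\Omega I+\frac12TI^2$. For
$Z=z_1+\I z_2$ the equation reads
$\dot Z=-\I(\Omega+\frac12T|Z|^2)Z+\eps F(x,Z,\bar Z)$. If
$\Omega=\langle k,\omega\rangle$, every response solution satisfies
\[
 \frac{\I T}{2}\int_{\T^n}\e^{\I\langle k,\theta\rangle}|Z|^2Z\,{\rm d}\theta
 =\eps\int_{\T^n}\e^{\I\langle k,\theta\rangle}F(\theta,Z,\bar Z)\,{\rm d}\theta .
\]
For almost every $t$ the last integral is non-zero at $Z=0$. A small response
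solution then has $|T|\max|Z|^3\ge c|\eps|$. So there is none if $T=0$, and
\eqref{close} fails for $\vartheta>\frac13$.
\end{ex}

\begin{ex}\label{extwo}\textbf{(Weakly coupled rotators)}
Take $m=n$ and $H_0=\frac12|y|^2+\frac12|I|^2$, with the resonant maximal torus
$y=\omega$, $I=0$. A non-degenerate minimum of the averaged potential corresponds
to a hyperbolic torus for $\eps<0$ and to an elliptic one for $\eps>0$. In the
second case the normal frequencies are of order $\sqrt\eps$, and for $n\ge2$ they
cross a dense set of resonances as $\eps\to0$. This is why the tori of~\cite{GG}
are constructed for a set of $\eps$ with dense complement. By
Theorem~\ref{resonant}, for almost every $t$ there is a continuation for all
$\eps$ in an interval around zero.
\end{ex}

\begin{remarks}
\item[(i)] In Example~\ref{exone} any number of the $\Omega_j$ may be resonant at
the same time, each with its own resonance vector~$k$.
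\item[(ii)] It matters that~\eqref{close} holds for all~$j$. Resonant tori of
higher dimension surrounding an elliptic torus can leave other tori with
frequency vector~$\omega$. These wind around the central torus and may be close
to it in $C^0$ without being close in~$C^j$.
\end{remarks}

\section{Main results}\label{main}

Put $d=m+p$. From now on $J$ is the symplectic matrix on
$\R^{2d}=\{(u_x,u_y,u_z)\}$, we write
$\partial_\omega=\langle\omega,\partial_\theta\rangle$, and $[\,\cdot\,]$ is the
mean value over~$\theta$. For a Hamiltonian matrix $A$ we let
$h_A(\zeta)=-\frac12\langle JA\zeta,\zeta\rangle$ be its Hamiltonian.

The functions $f_t$ form a bounded set in the Banach space $\mathcal H$ of
bounded holomorphic functions on a fixed complex neighbourhood of the
unperturbed tori. We treat $\pi=(\lambda,f_t)$ as a parameter in
$\C^s\times\mathcal H$, and also write $\pi=(\lambda,t)$. A real $\pi$ is
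\emph{admissible} if $(\omega,w_0,\nu)\in P$ and $0<|\eps|\le\eps_0$; for
Theorem~\ref{resonant} we also require~\eqref{critical}.

\subsection{Charts and models}

With a modifying term $\mu\in\R^m$, cf.~\cite{Mos67}, define
\[
 G(\theta,u;\mu,\pi)=H(\theta+u_x,y_0+u_y,z_0+u_z,\nu)
 -\langle\omega,u_y\rangle-\langle\mu,u_x\rangle
\]
for $u$ in a fixed small complex ball. Continuations are the solutions, with
$\mu=0$, of
\[
 \cR(u):=\partial_uG(\theta,u)+J\partial_\omega u=0 .
\]
The residual $\cR$ is the $L^2$-gradient of the action (cf.~\cite{Per})
\[
 \cA_G(u)=\bigl[G(\theta,u)+\tfrac12\langle J\partial_\omega u,u\rangle\bigr].
\]
For $a\in\R^m$, replacing $u$ by $u(\cdot+a)+(a,0,0)$ changes the action by
$-\langle\mu,a\rangle$. Differentiating at $a=0$ we get, for every smooth $u$,
\begin{equation}\label{noether}
 |\mu|\le C\,(1+\|u\|_{C^1})\,\|\cR(u)\|_{C^0}.
\end{equation}

We use three kinds of transformations, each with its rule for the new Hamiltonian.
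\begin{itemize}
\item A constant affine symplectic map $B$, with $G\mapsto G\circ B$.
\item A periodic rotation $\e^{S(\theta)}$, where $S$ is linear in $\theta$ with
commuting Hamiltonian values, with $G\mapsto G\circ\e^{S}-h_{S(\omega)}$.
\item The time-one map $\phi^1$ of a Hamiltonian $\chi(\theta,\cdot\,;\mu,\pi)$,
with $G\mapsto G\circ\phi^1-\int_0^1(\partial_\omega\chi)\circ\phi^a\,{\rm d}a$.
\end{itemize}
Each rule preserves the action of periodic functions, of any period that is a
multiple of~$2\pi$. For the first two this is immediate. For the third, put
$u_a=\phi^a(\theta,v(\theta))$ and note that
\[
 \tfrac{\rm d}{{\rm d}a}\bigl[\tfrac12\langle J\partial_\omega u_a,u_a\rangle\bigr]
 =[\langle\partial_\omega u_a,\partial_u\chi\rangle]
 =-[(\partial_\omega\chi)(\theta,u_a)].
\]

A \emph{chart} is a real analytic composition $u=\Phi(\theta,\zeta;\mu,\pi)$ of
such transformations, with new Hamiltonian~$G^\Phi$. It comes with an integer
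$q\ge1$ and a representation $\varrho$ of $(\Z/q\Z)^n$ by orthogonal symplectic
matrices, such that $X=\Phi$ and $X=G^\Phi$ are \emph{deck invariant}:
\[
 X(\theta+2\pi l,\zeta)=X(\theta,\varrho(l)\zeta)\qquad\text{for all }l\in\Z^n .
\]
We write $\xi=(\zeta,\mu)$, $E=\Fix\varrho\times\R^m$ and $g=[G^\Phi]$. The symbol
$\nabla$ is the gradient in~$\xi$. As $g$ is $\varrho$-invariant, $\nabla g$ is
tangent to~$E$. For $\xi\in E$ the function $u_\xi=\Phi(\cdot,\zeta;\mu,\pi)$ is
defined on $\T^n$ itself. Preservation of the action and its first variation give
\begin{equation}\label{action}
 \cA_G(u_\xi)=g(\xi),\qquad
 (\partial_\zeta\Phi)^T\,\cR(u_\xi)=\partial_\zeta G^\Phi(\cdot,\xi).
\end{equation}

\medskip\noindent
The scales of the induction are
\[
 K_i=2^{L^i},\qquad Q_i=\exp(\log^2K_i),
\]
where the large integer $L$ depends only on $n$, $d$ and~$\tau$. One step leads
from an index $i$ to an index $i'$ with
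\begin{equation}\label{index}
 i<i'\le i+4d+1 ,
\end{equation}
and we write $K,Q,K',Q'$ for $K_i,Q_i,K_{i'},Q_{i'}$. We only use indices with
$K\ge|\log\eps_0|$, so $K$ is as large as we wish. Then $Q'\ge Q^{L^2}$, every
fixed power of $K'$ is smaller than~$Q$, and every fixed power of $Q'$ is smaller
than $\exp(\log^3K)$. Constants $C,c>0$ do not depend on $i$, $\pi$ or~$\eps_0$.

An \emph{$i$-cell} is a set $\cC=\Lambda\times\Sigma$ of pairs $(\lambda,t)$.
Here $\Lambda\subset\R^s$ is a dyadic cube of side $2^{-K^2}$, and $\Sigma$
confines each $t_{k\ell}$ with $|k|\le K^3$ to a dyadic interval of length
$2^{-K^2}$. The cells form nested partitions. An $i$-cell has diameter at most
$\e^{-K^2/2}$ in $\C^s\times\mathcal H$.

\begin{definition}\label{model}
A \emph{model} of radius $\rho\le\exp(-\log^3K)$ over an $i$-cell $\cC$ consists
of a chart with $q\le K$ and an open subset $O$ of $E$, contained in
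$\{|\xi|\le\rho\}$, with the following properties.
\begin{itemize}
\item[\rm(M1)] For $|\mathrm{Im}\,\theta|<1/K$, $|\xi|<1/Q$ and
$\mathrm{dist}(\pi,\cC)<1/Q$, both $\Phi$ and $G^\Phi$ are holomorphic and
bounded by~$Q$, and $|G^\Phi-g|\le\e^{-K^6}$.
\item[\rm(M2)] For $\pi\in\cC$ we have $|\nabla g|\ge\e^{-K}$ on $\partial O$, and
$\deg(\nabla g,O)\ne0$.
\item[\rm(M3)] For $\pi\in\cC$ and $\xi\in O$ we have
$|u_\xi|+|\partial_\theta u_\xi|\le\frac1{10}-\frac1K$ on
$|\mathrm{Im}\,\theta|<1/K$.
\end{itemize}
\end{definition}

\noindent
On a space of dimension zero the degree is~$1$. Fix $\vartheta'>\vartheta$, with
$\vartheta'<\frac13$ for Theorem~\ref{elliptic} and $\vartheta'<1$ for
Theorem~\ref{resonant}. The hypotheses of the two theorems on $H_0$ enter only
through the first of the following propositions.

\begin{proposition}\label{start}
Let the $i$-cell $\cC$ contain an admissible point with
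$K_{i-1}<|\log|\eps||\le K_i$. There is $i'$ as in~\eqref{index} such that every
$i'$-cell in $\cC$ carries a model of radius $C|\eps|^{\vartheta'}$, with
$|u_\xi|\le Q'^C|\eps|^{\vartheta'}$ for $\xi\in O$ and
$|\mathrm{Im}\,\theta|<2/K'$.
\end{proposition}

\begin{proposition}\label{step}
Let the $i$-cell $\cC=\Lambda\times\Sigma$ contain an admissible point and carry a
model $(\Phi,O)$ of radius~$\rho$, and let $|\eps|\ge\e^{-K}$ on~$\cC$. There are
$i'$ as in~\eqref{index} and a set $\Sigma_*\subset\Sigma$ with
\[
 \PP(\Sigma_*)\le\e^{-K^4/3}\,\PP(\Sigma)
\]
for which the following holds. Every $i'$-cell $\cC'\subset\cC$ that contains an
admissible point with $t\notin\Sigma_*$ carries a model $(\Phi',O')$ of radius
$2\e^{-2K}$. For $\pi\in\cC'$, $\xi\in O$ and $\xi'\in O'$ it satisfies
\begin{equation}\label{increment}
 |u'_{\xi'}-u_\xi|\le Q'^C(\rho+\e^{-2K})\qquad\text{on }|\mathrm{Im}\,\theta|<2/K'.
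\end{equation}
\end{proposition}

\subsection{Consequences}

\begin{proof}[Proof of Theorems \ref{elliptic} and \ref{resonant}]
Apply Proposition~\ref{start} to every cell that satisfies its hypothesis, and
then apply Proposition~\ref{step} repeatedly to all resulting models over cells
with admissible points. The condition $|\eps|\ge\e^{-K}$ holds on all these
cells. An $i$-cell receives at most one model for each starting index, so at
most $i$ models. At most $C2^{sK_i^2}$ cubes $\Lambda$ of index $i$ occur. The
union $\cN$ of all sets $\Sigma_*$ therefore has measure at most
\[
 \sum_{K_i\ge|\log\eps_0|}C\,i\,2^{sK_i^2}\,\e^{-K_i^4/3},
\]
which gives~\eqref{measure}.

The case $\eps=0$ is trivial. Let $\pi$ be admissible with $t\notin\cN$. It lies
in an infinite nested sequence of cells with models, each derived from the
preceding one. Denote their scales by $K_{(1)}<K_{(2)}<\cdots$. By~(M2) the $l$th
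model has a critical point $\xi_l=(\zeta_l,\mu_l)\in O$ of~$g$. Put
$u_l=u_{\xi_l}$. The matrix $\partial_\zeta\Phi$ is symplectic, so its inverse is
bounded by~$Q^C$. Hence (M1) and~\eqref{action} show that $\cR(u_l)\to0$
uniformly. Also $\mu_l\to0$.

The first two scales are bounded by a power of $|\log|\eps||$, so the
corresponding factors $K^C$ and $Q^C$ are $|\eps|^{-o(1)}$. The two propositions
and Cauchy's estimate give $\|u_2\|_{C^j}\le C_j|\eps|^\vartheta$. For $l\ge2$ we
obtain from~\eqref{increment} that
\[
 |u_{l+1}-u_l|\le\e^{-K_{(l-1)}}\quad\text{on }|\mathrm{Im}\,\theta|<K_{(l-1)}^{-\Upsilon},
 \qquad\Upsilon=L^{8d+2}.
\]
The $C^j$-norms of these differences have sum at most
$C^{j+1}(j!)^{1+\Upsilon}\sum_{l}\e^{-K_{(l)}/2}$, and the last sum is smaller
than~$|\eps|$. Thus $u_l$ converges to a Gevrey function $u$ that
satisfies~\eqref{close} and solves $\cR(u)=0$ with $\mu=0$.
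\end{proof}

\begin{corollary}\label{count}
Let $H_0(y,I)$ be an analytic integrable Hamiltonian with $n+p$ degrees of
freedom. Suppose that at $(y_0,I_0)$ its Hessian is invertible and its frequency
vector is $(\omega,0)$, with $\omega$ Diophantine. For almost every $t$ and all
sufficiently small $|\eps|$, the Hamiltonian $H_0+\eps f_t$ has at least $2^p$
invariant $n$-tori with frequency vector~$\omega$. As $\eps\to0$ they converge in
$C^\infty$ to distinct subtori of the resonant torus.
\end{corollary}

\begin{proof}
The coefficients $t_{k0}$ with $k=(0,\pm e_j)$ add linear combinations of
$\cos\varphi_j$ and $\sin\varphi_j$ to~$V_t$. By Sard's theorem
$V_t(y_0,\cdot,I_0)$ is a Morse function on $\T^p$ for almost every~$t$. It then
has at least $2^p$ critical points. Apply Theorem~\ref{resonant} for a sequence
$\gamma\to0$.
\end{proof}

\section{Proof of the propositions}\label{proofs}

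In Sections~\ref{rotating} and~\ref{nextchart} the exponents $C$ in factors $Q^C$
do not depend on~$L$. We put
\[
 r=Q'^{-1/4}\le Q^{-L^2/4}
\]
and take $L$ so large that all these factors are at most $r^{-1/10}$. We also
require $L\ge23$ and $L>(\tau+1)(2d+2)$.

\subsection{Co-rotating co-ordinates}\label{rotating}

The following lemma provides a rotation that removes all resonances up to an
order much larger than that of the rotation itself.

\begin{lemma}\label{rotation}
Let $\omega_0$ satisfy~\eqref{dioph} and let $q\le K$. Let $A$ be a real
Hamiltonian matrix with $\|A\|\le Q^4$, whose eigenvalues have imaginary parts
$\alpha_1,\dots,\alpha_{2d}$. There are $i'$ as in~\eqref{index}, a multiple
$q'\le K'$ of $q$, and vectors $\kappa_l\in\frac1{q'}\Z^n$ with
$|\kappa_l|\le K'$, such that
\begin{equation}\label{divisors}
 k+\sum_lj_l\kappa_l\ne0\quad\Longrightarrow\quad
 |\langle k,\omega_0\rangle+\langle j,\alpha\rangle|\ge1/Q
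\end{equation}
for all $(k,j)\in\frac1q\Z^n\times\Z^{2d}$ with $|k|+|j|\le K'^{23}$.

Let $S(\theta)$ act as $\I\langle\kappa_l,\theta\rangle$ on the generalized
eigenspace of the $l$th eigenvalue. This defines real Hamiltonian matrices which
vanish on the generalized kernel of $A$ and commute with every matrix that
commutes with~$A$. The torus $\G=\{\e^{S(\theta)}\mid\theta\in\R^n\}$ is bounded
by~$Q^C$.
\end{lemma}

\begin{proof}
Put $\eta=1/K_{i+4d+3}\ge1/Q$ and call $(k,j)$ resonant if
$|\langle k,\omega_0\rangle+\langle j,\alpha\rangle|\le\eta$. For
$0\le h\le2d+1$ let $\mathcal V_h$ be the span of the resonant vectors of norm at
most $M_h=K_{i+2h}$. Among these vectors choose $v_1,\dots,v_a$ whose $j$-parts
form a basis of the span of all their $j$-parts.

Let $v$ be another resonant vector of norm at most $M_h$. Cramer's rule gives
integers $c_0\ne0,c_1,\dots,c_a$, of size at most $M_h^{2d}$, with
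$c_0v-\sum c_lv_l=(k,0)$. Then $qk\in\Z^n$, $|qk|\le CM_h^{2d+2}$ and
$|\langle qk,\omega_0\rangle|\le CM_h^{2d+1-L}$. By~\eqref{dioph} this forces
$k=0$. So $v_1,\dots,v_a$ is a basis of $\mathcal V_h$, and
$\dim\mathcal V_h\le2d$.

Hence $\mathcal V_h=\mathcal V_{h+1}$ for some $h\le2d$. Put $i'=i+2h+1$, so that
$K'=M_h^L$ and $M_{h+1}=K'^L$. Solve the equations $k+\sum j_l\kappa_l=0$ for
$(k,j)=v_1,\dots,v_a$ by Cramer's rule. The solution has size at most
$CM_h^{2d}$ and a common denominator $q'\le qM_h^{2d}$ divisible by~$q$. The
equation then holds on all of $\mathcal V_{h+1}$, which proves~\eqref{divisors}.

In particular $|\alpha_l\pm\alpha_{l'}|\le\eta$ implies
$\kappa_l\pm\kappa_{l'}=0$. Thus $S$ is well defined, real, and zero on the
generalized kernel. It is Hamiltonian because two generalized eigenspaces are
symplectically orthogonal unless their eigenvalues are opposite. Eigenvalues
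with different $\kappa_l$ are at least $\eta$ apart. The resolvent integral
therefore bounds the spectral projection belonging to each value of $\kappa_l$
by~$Q^C$.
\end{proof}

\subsection{The next chart}\label{nextchart}

In Sections~\ref{nextchart}--\ref{transfer} we prove Proposition~\ref{step}.
Choose an admissible $\pi_0\in\cC$, with frequency vector $\omega_0$. Apply
Lemma~\ref{rotation} to $A=J\partial_\zeta^2g(0;\pi_0)$, which commutes
with~$\varrho$.

The compact abelian group generated by $\varrho$ and $\G$ is bounded by~$Q^C$.
Average the Euclidean metric over it, and take the polar decomposition of the
symplectic form with respect to the averaged metric. This gives an invariant
compatible complex structure, and hence a symplectic matrix $B$ with
$\|B^{\pm1}\|\le Q^C$ that makes the group orthogonal. We absorb $B$ in~$\Phi$.
This changes the bounds in (M1) and (M2) by factors $Q^C$ only.

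As $O$ contains a critical point, we have $|\nabla g(0;\pi_0)|\le r^3$. Therefore
\[
 g=\text{const}+h_A+O(Q^Cr^3)\qquad\text{for }|\zeta|<r,\quad|\mu|<r^3,\quad|\pi-\pi_0|<r^3 .
\]
We apply the averaging Lemma~\ref{averaging} twice, with $R=Q^C$ and $M=K'^7$.

\medskip\noindent
\emph{Averaging over $\G$.} The divisors are bounded below by~\eqref{divisors}
with $k=0$. We obtain a map $\psi(\zeta;\mu,\pi)$, independent of $\theta$ and
commuting with~$\varrho$, and a function $\bar g$, invariant under $\G$
and~$\varrho$, such that
\begin{equation}\label{first}
 |\psi-\id|\le Q^Cr^2,\qquad|g\circ\psi-\bar g|\le\e^{-K'^7},\qquad
 \bar g=\text{const}+h_A+O(Q^Cr^3)
\end{equation}
for $|\zeta|<Q^{-C}r$.

\medskip\noindent
\emph{Rotation.} The chart
$\Phi^\flat(\theta,\zeta)=\Phi(\theta,\psi(\e^{S(\theta)}\zeta))$ has the
representation $\varrho'(l)=\varrho(l)\e^{2\pi S(l)}$ of $(\Z/q'\Z)^n$. For
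$|\mathrm{Im}\,\theta|<4/K'$ and $|\zeta|<Q^{-C}r$ its Hamiltonian $G^\flat$
satisfies
\begin{equation}\label{flat}
 |G^\flat-g^\flat|\le2\e^{-K^6},\qquad\text{where}\quad g^\flat=\bar g-h_{S(\omega)} .
\end{equation}
The function $g^\flat$ is invariant under $\G$ and~$\varrho'$.

\medskip\noindent
\emph{Averaging over $\theta$.} The linear part is now $A-S(\omega_0)$. Use
co-ordinates in which $\varrho$ and $\G$ are diagonal and $A$ is triangular. If
$\e^{\I\langle k',\theta\rangle}\zeta^j$ is deck invariant, then invariance under
$q\Z^n$ shows that $k=k'-\sum j_l\kappa_l$ lies in $\frac1q\Z^n$. The divisor of
this monomial has imaginary part
$\langle k,\omega_0\rangle+\langle j,\alpha\rangle$. So~\eqref{divisors} applies
whenever $k'\ne0$ and $|k'|,|j|\le M^3$. We obtain a chart
$\Phi'=\Phi^\flat\circ\Psi$ for which $g'=[G^{\Phi'}]$ satisfies
\begin{equation}\label{second}
 |\Psi-\id|\le Q'^C\e^{-K^6},\qquad|G^{\Phi'}-g'|\le\e^{-K'^7},\qquad
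 |g'-g^\flat|\le3\e^{-K^6}.
\end{equation}

All these maps and functions are holomorphic and bounded by $Q'$ for
$|\mathrm{Im}\,\theta|<2/K'$, $|\pi-\pi_0|<r^3$ and $\xi$ in
\[
 \cW=\{|\zeta|<r^{3/2},\ |\mu|<r^3\}.
\]
From here on we stay in $\frac12\cW$ and close to~$\cC$, where each derivative
costs a factor~$Q'^C$.

Let $E'=\Fix\varrho'\times\R^m$. Both $E$ and $E'$ are $\G$-invariant, and they
have the same subspace $E^0$ of $\G$-fixed vectors. For $\pi\in\cC$ let
$\tilde O\subset E$ be the preimage of $O$ under $(\zeta,\mu)\mapsto(\psi,\mu)$.
By~\eqref{first} this map is a diffeomorphism onto a neighbourhood of the closure
of~$O$, and $\tilde O\subset\frac14\cW$.

\subsection{Clusters are small}

Put $\beta=\e^{-K^5}$. For given $\pi\in\cC$, a \emph{cluster} is a connected
component of
\[
 \{\xi\in E'\cap\cW\mid|\nabla g^\flat(\xi)|<\beta\}.
\]

\begin{lemma}\label{small}
There is $\Sigma_*\subset\Sigma$ with $\PP(\Sigma_*)\le\e^{-K^4/3}\PP(\Sigma)$ and
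with the following property. Let $(\lambda,t)\in\cC$ be admissible with
$t\notin\Sigma_*$, and let $\xi_0\in\tilde O\cap E^0$ be a critical point
of~$g^\flat$. Then the cluster of $\xi_0$ lies in the ball
$|\xi-\xi_0|<\e^{-2K}$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for an admissible $(\lambda,t)$ and
some~$\xi_0$. Then the cluster contains a path that runs inside the ball from
$\xi_0$ to a point $\xi_*$ of its boundary. In this proof $u_\xi$ refers to the
chart~$\Phi^\flat$, and $U_\xi=(x_\xi,w_\xi)$ is the corresponding
map~\eqref{embedding}. We write $\approx$ for equality up to $Q'^C\beta$.

\medskip\noindent
\emph{Step 1. Approximate tori.} Along the path, \eqref{action}, \eqref{flat}
and~\eqref{noether} give $\cR(u_\xi)\approx0$ and $\mu\approx0$. Differentiate the
identity $[G^\flat]=\cA_G(u_\xi)$ with respect to $\mu$, and with respect to the
perturbation in a direction $F\in\mathcal H$ with $\|F\|\le1$. The variation of
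$u_\xi$ contributes a term $\approx0$. Since $|\partial_\mu g^\flat|<\beta$, we get
\begin{equation}\label{variation}
 [(u_\xi)_x]\approx0,\qquad\partial_Fg^\flat(\xi)\approx\eps\,[F\circ U_\xi].
\end{equation}
The values of $g^\flat$ along the path form an interval of near-critical values.
By Yomdin's estimate~\eqref{yomdin} with $l=1$, its length is at most
$Q'^C\beta^{1/2}$.

\medskip\noindent
\emph{Step 2. A distance function.} For Theorem~\ref{elliptic} let $\iota$ be the
co-ordinates with which the monomials in~\eqref{brick} are formed. For
Theorem~\ref{resonant} let $\iota=(y,I,\cos\varphi,\sin\varphi)$. In both cases
$w\mapsto\iota(w,\nu)$ is an immersion.

Since $\xi_0$ is fixed by $\G$, the function $u_{\xi_0}$ is one of those in~(M3).
So $U_{\xi_0}$ parametrises a graph $w=\Gamma(x)$, with $\Gamma$ holomorphic and
bounded for $|\mathrm{Im}\,x|<1/(2K)$. On the real torus, $\iota\circ\Gamma$
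depends on the point of $O$ and on $\pi\in\cC$ with Lipschitz constant~$Q^C$. Take
an $\e^{-K^2}$-net in $O$ and truncate the Fourier series of the corresponding
functions at~$\pi_0$. This gives a family of at most $\e^{CK^2}$ uniformly bounded
trigonometric polynomials $W(x)$ of degree at most $K^3$. The family does not
depend on $\lambda$, $t$ or~$\xi_0$, and one of its members satisfies
$|W-\iota\circ\Gamma|\le\e^{-K^2/4}$ on~$\T^n$. With this $W$ put
\[
 D(x,w,\nu)=\sum_a\bigl(\iota_a(w,\nu)-W_a(x)\bigr)^2,\qquad
 \delta(\xi)=\max_{\T^n}D\circ U_\xi .
\]
Then $\delta(\xi_0)\le\e^{-K^2/2}$. We claim that $\delta(\xi_*)>\e^{-5K}$.

Suppose not, and put $\Delta=\e^{-5K/2}$. For $|\mathrm{Im}\,\theta|<1/K'$ we have
$|u_{\xi_*}-u_{\xi_0}|\le Q'^C\e^{-2K}$. Hence
$x_{\xi_*}(\theta)=x_{\xi_0}(\theta+\phi(\theta))$ defines a periodic function
$\phi$ with values in $\C^m$, holomorphic and bounded by $1$ on this strip. As
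$\iota$ is an immersion,
\[
 U_{\xi_*}(\theta)=U_{\xi_0}(\theta+\phi(\theta))+O(\Delta)\qquad\text{for real }\theta .
\]
Both tori solve the equation for $\dot x$ up to $Q'^C\beta$. Comparing the two
equations gives $\partial_\theta x_{\xi_0}\cdot\partial_\omega\phi=O(\Delta)$, so
$\partial_\omega\phi=O(\Delta)$. Estimate the Fourier coefficients of $\phi$
by~\eqref{dioph} up to order $K'^2$ and by analyticity beyond. This yields
$\phi=[\phi]+O(Q\Delta)$. Next average the identity
$(u_{\xi_*})_x=\phi+(u_{\xi_0})_x(\theta+\phi)$ and use~\eqref{variation} to get
$[\phi]=O(Q\Delta)$. Thus $u_{\xi_*}-u_{\xi_0}=O(Q\Delta)$. Both values of $\mu$
are $\approx0$, and $\partial_\zeta\Phi^\flat$ has an inverse bounded by~$Q'^C$.
Therefore $\e^{-2K}=|\xi_*-\xi_0|\le Q'^C\Delta$. This is false, and the claim
follows.

\medskip\noindent
\emph{Step 3. Independent actions.} By continuity there are points
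$\xi_1,\dots,\xi_{s+1}$ on the path with $\delta(\xi_l)=\e^{-5lK}$. The function
$D\circ U_{\xi_l}$ is holomorphic and bounded for $|\mathrm{Im}\,\theta|<1/K'$. So
on $\T^n$ it is within $\e^{-K'/2}$ of a trigonometric polynomial of
degree~$K'^2$. By Bernstein's inequality it exceeds half its maximum on a ball of
radius $cK'^{-2}$. The moments $m_{lj}=[D^j\circ U_{\xi_l}]$ therefore satisfy
\[
 Q^{-1}\e^{-5ljK}\le m_{lj}\le\e^{-5ljK},\qquad 0\le m_{0j}\le\e^{-K^2/2}
 \qquad(1\le l,j\le s+1).
\]
Among all permutations $l\mapsto j(l)$, the sum $\sum l\,j(l)$ is minimal only for
the decreasing one. Its term dominates the determinant of $(m_{lj}-m_{0j})$.
Hence this matrix has an inverse bounded by~$\e^{CK}$.

For $b\in\R^{s+1}$ put $F_b=\e^{-K^4}\sum_{j=1}^{s+1}b_jD^j$. The powers $D^j$
have degree at most $2s+2$ in $\iota$ and at most $CK^3$ in the angles. So
$f_t+F_b=f_{t+v(b)}$, where $v$ is linear and supported on $|k|\le CK^3$. For
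$|b_j|\le2$, both $\|F_b\|$ and the entries of $v(b)$ are at most $\e^{-K^4/2}$.
Define $Y=(Y_1,\dots,Y_{s+1})$ by
\[
 Y_l(\xi_0,\dots,\xi_{s+1},\lambda,b)=
 g^\flat(\xi_l;\lambda,f_t+F_b)-g^\flat(\xi_0;\lambda,f_t+F_b).
\]
By~\eqref{variation} we have
$\partial_{b_j}Y_l\approx\eps\e^{-K^4}(m_{lj}-m_{0j})$ at our points and $b=0$.
Recall that $|\eps|\ge\e^{-K}$. Together with Step~1 this gives, at $b=0$,
\begin{equation}\label{degenerate}
 |Y|\le\beta^{1/3},\qquad|\partial_{(\xi_0,\dots,\xi_{s+1})}Y|\le\beta^{1/3},\qquad
 \|(\partial_bY)^{-1}\|\le\e^{2K^4}.
\end{equation}

\medskip\noindent
\emph{Step 4. The measure.} For each $W$ let $\Sigma_W$ be the set of
$t\in\Sigma$ for which~\eqref{degenerate} holds at $b=0$, for some $\lambda$ in the
closure of $\Lambda$ and some $\xi_0,\dots,\xi_{s+1}$ in the closure of
$E'\cap\frac12\cW$. This set is closed in~$\Sigma$. We have shown that the union
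$\Sigma_*$ of the $\Sigma_W$ has the property stated in the lemma.

Fix $W$ and any $t\in\Sigma$. If $t+v(b)\in\Sigma_W$, then the function $Y$
belonging to $t$ satisfies~\eqref{degenerate} at some point with this value
of~$b$. By Lemma~\ref{sard}, such $b\in[-1,1]^{s+1}$ have measure at most
$\e^{CK^4}\beta^{1/6}\le\e^{-K^4}$. By Fubini's theorem there is a $b$ with
\[
 \PP\{t\in\Sigma\mid t+v(b)\in\Sigma_W\}\le\e^{-K^4}\PP(\Sigma).
\]
The translation by $v(b)$ moves at most $K^C$ co-ordinates. On $\Sigma$ each of
them is uniformly distributed in an interval of length at least $2^{-K^2}$. Hence
\[
 \PP(\Sigma_W)\le\bigl(\e^{-K^4}+K^C2^{K^2}\e^{-K^4/2}\bigr)\PP(\Sigma).
\]
Summing over the at most $\e^{CK^2}$ polynomials $W$ completes the proof.
\end{proof}

\subsection{Transfer of the degree}\label{transfer}

Let the $i'$-cell $\cC'\subset\cC$ contain an admissible point $\pi_1$ with
$t\notin\Sigma_*$. We first work at $\pi=\pi_1$. The degree of a gradient does not
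depend on the co-ordinates. So (M2) and~\eqref{first} give
\begin{equation}\label{margin}
 |\nabla\bar g|\ge Q^{-C}\e^{-K}\ \text{ on }\partial\tilde O,\qquad
 \deg(\nabla\bar g,\tilde O)\ne0 .
\end{equation}
Split $E=E^0\oplus E^1$ orthogonally and write $\xi=(\xi^0,\zeta^1)$. On $E^1$ all
$\kappa_l$ are non-zero. By~\eqref{divisors} the eigenvalues of $A$ on $E^1$ have
modulus at least $1/Q$, so the inverse of $A$ on $E^1$ is bounded by~$Q^C$. By
$\G$-invariance $\partial_{\zeta^1}\bar g$ vanishes on $E^0$. With~\eqref{first}
we get
\[
 \partial_{\zeta^1}\bar g=\bigl(-JA+O(Q^Cr)\bigr)\zeta^1 .
\]
These two exponents $C$ again do not depend on~$L$, so the matrix in brackets is
invertible. Thus all critical points of $\bar g$ in $\tilde O$ lie in~$E^0$. On
$E^0$ we have $\nabla\bar g=\nabla g^\flat$. The product formula for the degree
gives
\begin{equation}\label{fixeddegree}
 \deg(\nabla g^\flat|_{E^0},\tilde O\cap E^0)=\pm\deg(\nabla\bar g,\tilde O)\ne0 .
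\end{equation}

The critical points in $\tilde O\cap E^0$ form a compact set, so they lie in
finitely many clusters. Let $O'$ be one of these, containing the critical
point~$\xi_0=(\zeta_0,\mu_0)$. By Lemma~\ref{small} it lies within $\e^{-2K}$
of~$\xi_0$. Hence $|\nabla g^\flat|=\beta$ on $\partial O'$, and~\eqref{margin}
implies $O'\cap E^0\subset\tilde O$. Since $\G$ is connected, $O'$ is
$\G$-invariant. By~\eqref{fixeddegree} and additivity we can choose $O'$ such
that the degree on $O'\cap E^0$ is non-zero. Lemma~\ref{equivariant} then gives
$\deg(\nabla g^\flat,O')\ne0$ in the space~$E'$.

For $\pi\in\cC'$, \eqref{second} and the size of $\cC'$ give
$|\nabla g'(\cdot\,;\pi)-\nabla g^\flat(\cdot\,;\pi_1)|\le\beta/2$. As
$\beta/2\ge\e^{-K'}$, this proves (M2) for $g'$ and~$O'$. Move the origin of
$\zeta$ to $\zeta_0\in\Fix\varrho'$. We have $|\mu_0|\le Q'^C\beta$
by~\eqref{noether}, so $O'$ now lies in the ball of radius $2\e^{-2K}$.
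Property~(M1) follows from~\eqref{second} and $1/Q'=r^4$.

For $\xi'\in O'$ and $\pi\in\cC'$ the function $u'_{\xi'}$ differs by at most
$Q'^C\e^{-2K}$ from $\Phi(\cdot,\psi(\zeta_0);\mu_0,\pi_1)$, and
$(\psi(\zeta_0),\mu_0)\in O$. This proves~\eqref{increment}. By Cauchy's estimate
the quantity in (M3) increases by less than $1/(2K)$ on
$|\mathrm{Im}\,\theta|<1/K'$, so (M3) holds as well.
Proposition~\ref{step} is proved.\qed

\subsection{The first models}

We prove Proposition~\ref{start}. Let $\pi_0\in\cC$ be the given admissible point
and $\eps$ its perturbation parameter. Note that $Q'=|\eps|^{-o(1)}$ and that
$\cC$ has diameter at most~$\eps^2$. Let $\pi_*$ be $\pi_0$ with $\eps$ replaced
by~$0$. At $\pi_*$ the function $G=G_*$ does not depend on $\theta$ and has a
critical point at $\xi=0$.

Apply Lemma~\ref{rotation} to $A=J\partial_u^2G_*(0)$ with $q=1$. In
Theorem~\ref{elliptic}, $\e^{S(\theta)}$ fixes $(u_x,u_y)$ and rotates each plane
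$(z_j,z_{p+j})$. In Theorem~\ref{resonant}, $A$ is nilpotent and $S=0$. We have
$G=\text{const}+h_A+O(r^3)$ for $|u|<r$ and $|\mu|,|\pi-\pi_*|<r^3$. Rotate and
average over $\theta$ as in Section~\ref{nextchart}. This gives a chart
$\Phi'=\e^S\circ\Psi$ that satisfies (M1) over every $i'$-cell in~$\cC$. In both
cases $\Phi'$ vanishes at $\xi=0$, $\pi=\pi_*$, by the last statement of
Lemma~\ref{averaging}. Hence $|u_\xi|\le Q'^C(|\xi|+|\eps|)$ for $\pi\in\cC$. It
remains to find a set $O$ of radius $C|\eps|^{\vartheta'}$ that satisfies~(M2).

\medskip\noindent
\emph{The case of Theorem~\ref{elliptic}.} We have
$h_{S(\omega_0)}=\langle\tilde\Omega,I\rangle$ for some $\tilde\Omega\in\R^p$. Put
\[
 g_0(\xi)=N(y_0+\zeta_y,I,\nu)-\langle\omega_0,\zeta_y\rangle
 -\langle\mu,\zeta_x\rangle-\langle\tilde\Omega,I\rangle .
\]
At $\pi_*$ Lemma~\ref{averaging} gives $g'=g_0+O(|\xi|^5)$. Therefore
\begin{equation}\label{nearg0}
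 |\nabla g'-\nabla g_0|\le Q'^C(|\xi|^4+|\eps|)\qquad\text{for }\pi\in\cC .
\end{equation}
Let $B$ be a large constant. Among the $p+1$ numbers
$\rho=B^l|\eps|^{\vartheta'}$, $0\le l\le p$, choose one for which no
$|\Omega_j-\tilde\Omega_j|$ lies in the interval $(\rho^2/B,B\rho^2)$. We claim
that, for suitable $B$ and $c$ and all small $\rho$,
\begin{equation}\label{cubic}
 |\nabla g_0|\ge c\rho^3\qquad\text{on }|\xi|=\rho .
\end{equation}

If not, there is a sequence with $B\to\infty$, $\rho\to0$, convergent points
of~$P$, and $\nabla g_0(\xi)=o(\rho^3)$ with $|\xi|=\rho$. The derivatives with
respect to $\mu$, $\zeta_x$ and $\zeta_y$ give $\zeta_x,\mu=o(\rho^3)$ and
$\zeta_y=-N_{yy}^{-1}N_{yI}I+o(\rho^2)$. The other derivatives give
\[
 \bigl(\Omega_j-\tilde\Omega_j+(TI)_j+o(\rho^2)\bigr)\sqrt{I_j}=o(\rho^3).
\]
Along a subsequence $I/\rho^2$ tends to some $I^*$ with $\sum I_j^*=\frac12$. If
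$I_j^*>0$ then $(\Omega_j-\tilde\Omega_j)/\rho^2$ is bounded. By the choice of
$\rho$ it tends to zero, and so $(TI^*)_j=0$. The principal minor of $T$ on the
support of $I^*$ thus vanishes, contrary to Definition~\ref{twist}. This
proves~\eqref{cubic}.

Let $O$ be the ball of radius $\rho$ in~$E'$. The torus of independent rotations of
the $p$ planes preserves $g_0$ and~$O$. On its fixed space $\zeta_z=0$ the origin is
the only critical point in $O$, and it is non-degenerate. By
Lemma~\ref{equivariant} we get $\deg(\nabla g_0,O)=\pm1$. Since
$\vartheta'<\frac13$, the error in~\eqref{nearg0} is $o(\rho^3)$, and (M2) follows.

\medskip\noindent
\emph{The case of Theorem~\ref{resonant}.} For $\pi\in\cC$ we have
$G-[G]=O(\eps)$. By Lemma~\ref{averaging},
\[
 g'=G_*+\eps V+O(Q'^C\eps^2),
\]
where $V$ is the averaged perturbation belonging to~$\pi_0$, centred at~$w_0$.
Write $\xi=(\zeta_\varphi,\hat\xi)$. The function $G_*$ depends only on $\hat\xi$,
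and its Hessian is invertible. Put $\rho=|\eps|^{\vartheta'}$ and
$\hat\rho=|\eps|^{(1+\vartheta')/2}$, and let
$O=\{|\zeta_\varphi|<\rho,\ |\hat\xi|<\hat\rho\}$. On the closure of $O$ we have,
by~\eqref{critical},
\[
 \partial_{\hat\xi}\,g'=\partial^2_{\hat\xi}G_*(0)\,\hat\xi+o(\hat\rho),\qquad
 \partial_{\zeta_\varphi}g'=\eps\bigl(\partial_\varphi^2V(0)\,\zeta_\varphi+o(\rho)\bigr).
\]
So the degree is $\pm1$, and $|\nabla g'|\ge\eps^2\ge\e^{-K'}$ on~$\partial O$.
Proposition~\ref{start} is proved.\qed

\appendix
\section{Auxiliary results}

\subsection{Averaging}

We need a version of Neishtadt's exponential averaging~\cite{Nei} with polynomial
constants. Let $\varrho$ be a representation as in the definition of a chart, and
let $A$ be a real Hamiltonian matrix commuting with~$\varrho$. The symbol
$\langle\,\cdot\,\rangle$ denotes one of two averages. The first is the mean
over~$\theta$. The second is the mean over a torus of orthogonal symplectic
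matrices commuting with $A$ and~$\varrho$; in that case all functions are taken
independent of~$\theta$. Put
$\cD=\partial_{\omega_0}+\langle A\zeta,\partial_\zeta\rangle$.

\begin{lemma}\label{averaging}
There is $C_0=C_0(n,d)$ such that the following holds for all large~$R$. Let
$\|A\|,q\le R$ and $0<\varsigma\le1$, and let $M$ be an integer with
$\max(1/\varsigma,\log^2R)\le M\le R$. Consider the deck invariant polynomials
with zero average whose Fourier order and degree in $\zeta$ are at most~$M^3$.
Assume that on this space all eigenvalues of $\cD$ have modulus at least~$1/R$.

Let $G$ be deck invariant and holomorphic for $|\mathrm{Im}\,\theta|<\varsigma$,
$|\zeta|<r$, with
\[
 |G-h_A-\mathrm{const}|\le R^{-3C_0}r^2,\qquad|\omega-\omega_0|\le R^{-3C_0},
\]
and put $\delta=\sup|G-\langle G\rangle|$. Then there is a composition $\Psi$ of
time-one maps of deck invariant Hamiltonians such that
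\[
 |\Psi-\id|\le R^{C_0}\delta/r,\qquad
 |G^\Psi-\langle G^\Psi\rangle|\le\e^{-M}\delta,\qquad
 |\langle G^\Psi\rangle-\langle G\rangle|\le R^{C_0}\delta^2/r^2
\]
for $|\mathrm{Im}\,\theta|<\varsigma/2$ and $|\zeta|<R^{-C_0}r$.

The construction is holomorphic in $(G,\omega)$ and real for real data. If $G$
depends on $\mu$, with $\partial_\zeta G=O(|\xi|)$ and
$G-\langle G\rangle=O(|\xi|^5)$, then $\Psi=\id+O(|\xi|^4)$ and
$G^\Psi=G+O(|\xi|^5)$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $\C^{2d}$ in which $\varrho$ and the torus are
diagonal and $A$ is upper triangular. Multiply the $l$th vector by $R^{-6l}$. The
off-diagonal entries of $A$ are then at most~$R^{-5}$. Our space of polynomials is
spanned by at most $R^C$ monomials. In the $\ell^1$-norm of the coefficients, the
diagonal part of $\cD$ has an inverse bounded by~$R$, and the off-diagonal part has
norm at most $2dM^3R^{-5}$. Moreover $\cD$ preserves the degree in $\zeta$ and the
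Fourier index. So $\cD^{-1}$ is bounded by $R^C$ in the supremum norm on the
product of any strip and any polydisc with equal radii.

Start with the strip of width $\varsigma$ and the polydisc of radius $r/(2d)$, and
shrink both to half their size in $M$ equal steps. All these domains are invariant
under the groups involved. Let $\Pi$ be the truncation at order~$M^3$. Starting
from $G_0=G$, let $G_{j+1}$ be the transform of $G_j$ by the time-one map of
\[
 \chi_j=\cD^{-1}\Pi(G_j-\langle G_j\rangle).
\]
Let $\delta_j$ be the supremum of $|G_j-\langle G_j\rangle|$ on the $j$th domain,
and put $P_j=\langle G_j\rangle-h_A-\text{const}$. Then $|\chi_j|\le R^C\delta_j$.
Taylor's formula and Cauchy's estimates give, on the next domain,
\[
 G_{j+1}=\langle G_j\rangle+(1-\Pi)(G_j-\langle G_j\rangle)+\{P_j,\chi_j\}
 -\partial_{\omega-\omega_0}\chi_j+O(R^C\delta_j^2/r^2).
\]
The three middle terms have zero average. As long as $|P_j|\le2R^{-3C_0}r^2$, they
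are bounded by $R^C(\e^{-M/8}+R^{-3C_0})\delta_j$. For $C_0$ large this gives
$\delta_{j+1}\le\delta_j/\e$ and $|P_{j+1}-P_j|\le R^C\delta_j^2/r^2$. So the
induction continues, and the three estimates follow by summation.

The operator $\cD^{-1}\Pi$ is real, does not depend on $(G,\omega)$, and preserves
the degree in~$\zeta$. This proves the remaining statements.
\end{proof}

\subsection{The degree of a vector field with torus symmetry}

The next lemma is classical, see~\cite{IV}. We include the short proof.

\begin{lemma}\label{equivariant}
Let a torus act orthogonally on a Euclidean space, with fixed space~$E^0$. Let $O$
be a bounded invariant open set and $X$ a smooth equivariant vector field near its
closure, without zeros on~$\partial O$. Then
$\deg(X,O)=\deg(X|_{E^0},O\cap E^0)$.
\end{lemma}

\begin{proof}
Let $\zeta^1$ be the component orthogonal to~$E^0$. Let $\chi$ be an invariant
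function with compact support in $O$, equal to $1$ near the zeros of $X$ in~$E^0$.
Adding a large multiple of $\chi\zeta^1$ to $X$ changes neither degree. The zeros
in $E^0$ are then isolated from the others, and their total index is
$\deg(X|_{E^0},O\cap E^0)$. For every large prime $l$ the torus has a subgroup of
order $l$ that acts freely outside~$E^0$. Passing to the quotient manifold shows
that the total index of the other zeros is divisible by~$l$. Hence it is zero.
\end{proof}

\subsection{Near-critical values}

We use the following case of Yomdin's quantitative Sard theorem, see~\cite{Yom}
and~\cite[Theorem~9.2]{YC}. Let $\phi$ map the unit ball of $\R^a$ to $\R^l$, where
$a\ge l$, and let $\|\phi\|_{C^{2a}}\le1$ and $0<\eta\le1$. Consider the values of
$\phi$ at the points where the $l$th largest singular value of its derivative is
at most~$\eta$. These values can be covered by
\begin{equation}\label{yomdin}
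 C(a,l)\,\eta^{\frac12-l}\quad\text{balls of radius }\eta .
\end{equation}
In particular their $\eta$-neighbourhood has measure at most $C\eta^{1/2}$.

\begin{lemma}\label{sard}
Let $R\ge2$, and let $Z$ be a set of points
$(\xi,\lambda,b)\in\R^a\times\R^s\times\R^{s+1}$ of norm at most~$R$. Let $Y$, with
values in $\C^{s+1}$, be holomorphic and bounded by $R$ on the complex
$1/R$-neighbourhood of~$Z$, and real at real points. Consider the points of $Z$
where
\[
 |Y|\le\eta,\qquad|\partial_\xi Y|\le\eta,\qquad\|(\partial_bY)^{-1}\|\le R .
\]
Their projection to the $b$-space has outer measure at most $R^C\eta^{1/2}$, with
$C=C(a,s)$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is smaller than a high power of $1/R$, and, after adding
a dummy variable, that $a\ge1$. Cover the points in question by $R^C$ balls of
radius $R^{-C_1}$ centred at such points, with $C_1$ large. By the Implicit
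Function Theorem, near each ball the set $Y=0$ is a graph $b=\phi(\xi,\lambda)$,
where $\phi$ is holomorphic on a ball of twice the radius. At each of our points in
the ball we have $|b-\phi(\xi,\lambda)|\le R^C\eta$. Since
$\partial_\xi\phi=-(\partial_bY)^{-1}\partial_\xi Y$ on the graph, also
$|\partial_\xi\phi(\xi,\lambda)|\le R^C\eta$. The rank of $\partial_\lambda\phi$ is
at most~$s$. Hence the $(s+1)$st singular value of the derivative of $\phi$ is at
most~$R^C\eta$. Rescale $\phi$ to the unit ball, apply~\eqref{yomdin} with
$l=s+1$, and sum over the balls.
\end{proof}

\end{document}
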